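\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title{Unimodular polynomials can be flat up to logarithms in mean square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$ we find a polynomial $P$ with $n$ coefficients, all of absolute value $1$, such that $\|P\|_4^4\le n^2+Cn\log^{22}n$. In this problem of Littlewood the error term had remained of order $n^{3/2}$, the order given by Gauss sums. The proof is topological and rests on the Fourier formula for the winding number.
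\end{abstract}
\maketitle

\section{Introduction}

A polynomial $P(z)=\sum_{k=0}^{n-1}a_kz^k$ is called unimodular if $|a_k|=1$ for all $k$. Its $L^2$ norm on the circle $\T$ is $\sqrt n$, and one would like to know how close $|P|$ can come to this constant. The classical measure of the distance is
\begin{equation}\label{eq:L4}
\|P\|_4^4-n^2=\int_\T\big(|P|^2-n\big)^2=2\sum_{u=1}^{n-1}|\gamma_u|^2,
\qquad \gamma_u=\sum_{k=0}^{n-1-u}a_{k+u}\ov{a_k},
\end{equation}
and Littlewood asked how slowly it can grow with $n$, see \cite{L66,S13}. The $\gamma_u$ are the aperiodic autocorrelations of the sequence $a_k$, so the same question arises in the design of radar signals. There $n^2$ divided by \eqref{eq:L4} is called the merit factor. See \cite{S16} for a survey.

The first answer came from Gauss sums. For $a_k=e^{i\pi k^2/n}$ the quantity \eqref{eq:L4} has order $n^{3/2}$. This goes back to Littlewood \cite{L61} and to Newman \cite{N65}, who deduced that $\|P\|_1$ can exceed $\sqrt n-C$. Schmidt \cite{S13} showed that the constant in front of $n^{3/2}$ is $2/\pi$, lowered it to $4/\pi^2$ by using Frank sequences, and asked whether any sequence of unimodular polynomials does better. We know of no later improvement. The generalized Barker sequences of Golomb and Scholtz \cite{GS65}, defined by $|\gamma_u|\le1$, would give the bound $2n$, but they are known only for finitely many lengths.

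In the uniform norm, Kahane \cite{K80} constructed unimodular polynomials with $|P|=(1+o(1))\sqrt n$. Bombieri and Bourgain \cite{BB09} reduced the error to $O(n^{7/18+\delta})$ for every $\delta>0$. For \eqref{eq:L4} this gives $n^{16/9+2\delta}$, which is weaker than what Gauss sums give.

All these problems ask to prescribe the absolute value of a function together with that of its Fourier transform. Our starting point is another problem of this kind. A smooth map $g:\T\to\T$ satisfies
\begin{equation}\label{eq:wind}
\wind g=\sum_j j\,|\widehat g(j)|^2 .
\end{equation}
Answering a question of Brezis, Bourgain and Kozma \cite{BK07} showed that for merely continuous maps the numbers $|\widehat g(j)|$ do not determine the winding number. Tao and Zou \cite{TZ26} recently found examples which are H\"older of order $\frac13$, and by a theorem of Kahane \cite{K10} this order is optimal. In that work \eqref{eq:wind} is an obstruction, to be overcome by roughness. Here we use it as a source of estimates, and prove the following.

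\begin{thm*}
For every $n\ge2$ there is a unimodular polynomial $P$ of degree $n-1$ with
\[
\int_\T\big(|P|-\sqrt n\,\big)^2\le C\log^{11}n
\qquad\text{and}\qquad
\|P\|_4^4\le n^2+Cn\log^{22}n .
\]
Its coefficients may be taken to be $q$-th roots of unity, for any given $q\ge\sqrt n$.
\end{thm*}

Thus the merit factor can be as large as $n^{1-o(1)}$, in place of $\sqrt n$. The mean of $|\gamma_u|^2$ is at most $C\log^{22}n$, so on average the Barker condition holds up to a power of the logarithm, for every length. The first inequality may also be written as $\|P\|_1\ge\sqrt n-Cn^{-1/2}\log^{11}n$, which sharpens Newman's theorem.

The powers of the logarithm are simply what the proof gives, and we have no matching lower bound. The theorem does not improve the known bounds for $\max|P|$ or for $\max|\gamma_u|$, and it says nothing about coefficients $\pm1$. It would be interesting to know whether an error of logarithmic size is possible in the uniform norm.

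\subsection{About the proof}

We take the $a_k$ to be equally spaced samples of $G(x)e^{i\pi nx^2}$, where $|G|=1$ on $[0,1]$ and $G=0$ elsewhere. Then $|P|$ is essentially $\sqrt n\,|TG|$, where $T$ is a free Schr\"odinger propagator. So it suffices to make $\|TG-\ov G\|_2^2$ nearly as small as $1/n$. The Gauss sum is the case $G=\mathbf 1_{[0,1]}$. There $T$ smears each of the two jumps over a length $n^{-1/2}$, and this is the origin of the exponent $\frac32$. We do not repair this defect where it occurs. We let the endpoint emit a wave, which travels into the interval and is absorbed very slowly.

The wave solves a boundary value problem in a strip of height about $1/n$. We look for a holomorphic function $g$ which has absolute value $1$ on the lower edge, and whose values $b$ on the upper edge satisfy $Tb=\ov b$. The second condition is linear over $\R$, so the Borsuk--Ulam theorem produces a solution built from a Blaschke product. Its winding number is at most $C\log^3n$. Formula \eqref{eq:wind} converts this into a bound on the Dirichlet integral of $g$ over the strip, so $g$ is nearly the same on the two edges. This is lemma \ref{lem:main}.

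That takes care of one endpoint. To join the solution to its mirror image we need a place where the wave has died out. We find one using a local form of \eqref{eq:wind}, lemma \ref{lem:quant}. It says that the Dirichlet integral grows quickly, as a function of the length of the strip, except when it is close to an arithmetic progression.

\subsection{Notations}

We write $e(x)=e^{2\pi ix}$ and $\widehat f(\xi)=\int_\R f(x)e(-x\xi)\,dx$. Functions on $\T$ are identified with $1$-periodic functions, and $\T$ has measure $1$. For an interval $J$, the intervals $2J$ and $3J$ have the same centre and two and three times the length. The letters $C$ and $c$ stand for positive absolute constants, not always the same ones.

The theorem is trivial for bounded $n$, so $n$ is assumed large. We fix
\[
L=\log n,\qquad M=\lfloor nL^{-6}\rfloor,\qquad \nu=L^2/M,\qquad \ell=L^{-5}.
\]
A quantity is \textbf{negligible} if it is $O(n^{-A})$ for every $A$, with a constant depending only on $A$. Examples are $2^{-L^2}$ and $e^{-\nu M}$. The letter $\eps$ stands for any positive negligible quantity, so fixed powers of $n$ may be absorbed into it.

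For $t\in\R$ let $T^t$ be the Fourier multiplier $e^{-i\pi t\xi^2/n}$, and let $T=T^1$. These operators are unitary on $L^2(\R)$, and $\ov{T^tf}=T^{-t}\ov f$. For $f\in L^1\cap L^2$,
\begin{equation}\label{eq:T}
Tf(y)=e^{-i\pi/4}\sqrt n\int f(x)e^{i\pi n(x-y)^2}\,dx .
\end{equation}
Finally, $\rho$ is a fixed even smooth function with $\mathbf 1_{[-1,1]}\le\rho\le\mathbf 1_{[-2,2]}$.

\section{Proof}

\subsection{One endpoint}

The first lemma is the device used by Fisher and Micchelli \cite{FM80} to compute widths of classes of analytic functions. It is a complex relative of the Hobby--Rice theorem. Blaschke products are allowed a constant factor of absolute value $1$.

\begin{lem}\label{lem:borsuk}
Let $\lambda_1,\dotsc,\lambda_r$, with $r\le2m+1$, be real-valued $\R$-linear functionals on the holomorphic functions in the unit disc. Assume that each depends on finitely many Taylor coefficients at $0$. Then there is a Blaschke product $B$ of degree at most $m$ with $\lambda_i(B)=0$ for all $i$.
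\end{lem}

\begin{proof}
Let $v\in\C^{m+1}\setminus\{0\}$, and consider the bounded holomorphic functions whose first $m+1$ Taylor coefficients are given by $v$. The Carath\'eodory--Fej\'er theorem \cite{CF11} says that exactly one of them has minimal supremum norm $N(v)$, and that it equals $N(v)B_v$ with $B_v$ a Blaschke product of degree at most $m$.

Since $N$ is a norm on $\C^{m+1}$, it is continuous. If $v_k\to v\ne0$, then any locally uniform limit of a subsequence of $N(v_k)B_{v_k}$ is minimal for $v$. Hence $B_{v_k}\to B_v$ locally uniformly. Uniqueness also gives $B_{-v}=-B_v$. So $v\mapsto(\lambda_i(B_v))_i$ is an odd continuous map from $S^{2m+1}$ to $\R^r$, and it has a zero by the Borsuk--Ulam theorem.
\end{proof}

Next we show that a few linear conditions make a sharp cut harmless to the spectrum. The argument is the multipole expansion of the Cauchy kernel, as in \cite{GR87}. Let $\Gamma$ be the polygonal path with vertices $0$, $-iM$, $M+1-iM$, $M+1$, and let
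\[
\Sigma=\Gamma\cup\big(\R\setminus(0,M+1)\big).
\]

\begin{lem}\label{lem:cut}
There is a complex subspace $\mathcal V\subset\C^M$ of codimension at most $CL^3$ with the following property. Let $(b_1,\dotsc,b_M)\in\mathcal V$ with all $|b_j|\le1$, and put
\begin{equation}\label{eq:h0}
b_+(x)=\sum_{j=1}^Mb_je(jx),\qquad h_0=b_+\mathbf 1_{[0,1/2]} .
\end{equation}
Then $b_+(0)=b_+(\frac12)=0$ and
\begin{equation}\label{eq:hidden}
|\widehat{h_0}(\xi)|\le\eps(1+|\xi|)^{-3}\qquad\forall\xi\in\Sigma .
\end{equation}
\end{lem}

\begin{proof}
Direct integration gives
\[
2\pi i\,\widehat{h_0}(\xi)=e(-\xi/2)H_-(\xi)-H_+(\xi),\qquad
H_\pm(\xi)=\sum_{j=1}^M\frac{(\pm1)^jb_j}{j-\xi}.
\]
On $\Sigma$ we have $|e(-\xi/2)|\le1$, so it is enough to make $H_\pm$ small there. Let $r_0=\lceil L^2\rceil$.

First require $\sum_j(\pm1)^jb_jj^r=0$ for $0\le r<r_0$ and both signs. The case $r=0$ says that $b_+(0)=b_+(\frac12)=0$. Expanding in powers of $j/\xi$ gives, for $|\xi|\ge2M$,
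\[
|H_\pm(\xi)|\le2M|\xi|^{-1}(M/|\xi|)^{r_0}\le\eps|\xi|^{-3}.
\]

Let $d(\zeta)=\dist(\zeta,[1,M])$. The set $\Sigma\cap\{|\xi|\le2M\}$ consists of five segments. Four of them start at $0$ or at $M+1$, and on them $d$ is comparable to $1$ plus the distance from that point. On the fifth, $d\ge M$. Hence this set is covered by $CL$ discs of the form $|\xi-\zeta|\le\frac12d(\zeta)$, with centres $\zeta\in\Sigma$. For each centre require
\[
\sum_j(\pm1)^jb_j(j-\zeta)^{-r-1}=0,\qquad0\le r<r_0 .
\]
In the disc, $(j-\xi)^{-1}=\sum_{r\ge0}(\xi-\zeta)^r(j-\zeta)^{-r-1}$ is a geometric series with ratio at most $\frac12$, and $|j-\zeta|\ge1$. So $|H_\pm|\le2^{1-r_0}M$ there. Altogether we imposed at most $CL^3$ conditions.
\end{proof}

\begin{lem}\label{lem:local}
Let $|t|\le1$. Let $w(\xi)$ be either $\rho(\xi/4M)$, or $\rho(\xi/2M)e^{-2\pi y\xi}$ with $0\le y\le1/M$. Define $\kappa$ by $\widehat\kappa(\xi)=w(\xi)e^{-i\pi t\xi^2/n}$. Then
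\[
|\kappa(x)|+|\kappa'(x)|\le\eps(1+|x|)^{-2}\qquad\forall\,|x|\ge\ell/4 .
\]
\end{lem}

\begin{proof}
The function $w$ is supported in $[-8M,8M]$, and $|w^{(r)}|\le C_rM^{-r}$. On this interval the quadratic phase $\Phi=2\pi x\xi-\pi t\xi^2/n$ satisfies $|\Phi'|\ge\pi|x|$, because $8M/n\le\ell/8$. Also $|\Phi''|\le2\pi/n$. Integrating by parts $r$ times bounds the left hand side by
\[
C_rM^2\Big(\frac1{M|x|}+\frac1{nx^2}\Big)^r\le C_rM^2n^{-r/2}(1+|x|)^{-r}.\qedhere
\]
\end{proof}

We denote by $\Theta_t$ the convolution with this $\kappa$ in the case $w=\rho(\xi/4M)$. Thus $\Theta_t=T^t\Theta_0$ on $L^2(\R)$, and $\Theta_t1=1$. Moreover $\Theta_tf=T^tf$ whenever $\widehat f$ is supported in $[-4M,4M]$.

\begin{lem}\label{lem:main}
There exist a $1$-periodic function $g$, holomorphic in a neighbourhood of $\{\Im z\ge0\}$, and a Schwartz function $\beta$ on $\R$, with the following properties. Put $b(x)=g(x+i\nu)=\sum b_je(jx)$.
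\begin{enumerate}
\item\label{it:g} $|g|=1$ on $\R$, and $\displaystyle\int_0^1\!\!\int_0^\nu|g'(x+iy)|^2\,dy\,dx\le CL^3$.
\item\label{it:beta} $T\beta=\ov\beta$, $\|\beta\|_2\le2$, and $\widehat\beta$ is supported in $[-4M,4M]$.
\item\label{it:close} $\|\beta-b\|_{C^1[0,1/2]}\le\eps$ and $\|\beta\|_{L^2(-\infty,0)}\le\eps$.
\item\label{it:coef} $b_j=0$ for $j<-M$, $|b_j|\le1$ for all $j$, and $|b_j|\le e^{-2\pi\nu j}$ for $j>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=\codim\mathcal V+1\le CL^3$. For a Blaschke product $B$ put
\[
g(z)=e(-Mz)B(e(z))=\sum_{j\ge-M}\alpha_je(jz),\qquad b_j=\alpha_je^{-2\pi\nu j},
\]
and define $b_+$ and $h_0$ by \eqref{eq:h0}. We require
\begin{equation}\label{eq:cond}
(b_1,\dotsc,b_M)\in\mathcal V,\qquad b_0=0,\qquad
b_{-j}=e^{i\pi j^2/n}\,\ov{\widehat{h_0}(j)}\quad(1\le j\le M).
\end{equation}
These are $2(M+K)$ real linear conditions on the first $2M+1$ Taylor coefficients of $B$. By lemma \ref{lem:borsuk} they hold for some $B$ of degree at most $M+K$. For this $B$ we have $|g|=1$ on $\R$ and $\wind g\le K$. Since $\sum|\alpha_j|^2=1$ we get $\|h_0\|_2\le1$, and \eqref{it:coef} follows. In particular \eqref{eq:hidden} applies.

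\smallskip\noindent\textbf{Step 1}: the Dirichlet integral. Put $h_1=b_+\mathbf 1_{[1/2,1]}$. Both $h_0$ and $h_1$ are Lipschitz, since $b_+$ vanishes at $0$, $\frac12$ and $1$. Splitting the integral $\frac1{2\pi i}\int_0^1b_+'\ov{b_+}$ at $\frac12$ gives
\[
\sum_{j=1}^Mj|b_j|^2=\sum_{j\in\Z}j|\widehat{h_0}(j)|^2+\sum_{j\in\Z}j|\widehat{h_1}(j)|^2 .
\]
For integers $j\le0$ we have $\widehat{h_1}(j)=-\widehat{h_0}(j)$. So by \eqref{eq:hidden} the negative terms on the right have a negligible sum. Hence
\[
\sum_{j=1}^Mj|b_j|^2\ge\sum_{j=1}^Mj|\widehat{h_0}(j)|^2-\eps
\stackrel{\eqref{eq:cond}}{=}\sum_{j=1}^Mj|b_{-j}|^2-\eps ,
\]
and therefore $\sum_{j\in\Z}j|b_j|^2\ge-\eps$. Now Parseval's identity and the winding number formula give
\[
\int_0^1\!\!\int_0^\nu|g'|^2=\pi\sum_jj\big(|\alpha_j|^2-|b_j|^2\big)
\stackrel{\eqref{eq:wind}}{\le}\pi\wind g+\eps\le CL^3 .
\]
This is \eqref{it:g}.

\smallskip\noindent\textbf{Step 2}: the function $\beta$. Define
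\[
\widehat h(\xi)=\rho(\xi/2M)\,\widehat{h_0}(\xi),\qquad\beta=h+\ov{Th}.
\]
Then $T\beta=Th+\ov h=\ov\beta$, and the rest of \eqref{it:beta} is clear. By \eqref{eq:hidden}, $h-h_0$ is negligible both in $L^2(\R)$ and in $C^1(\R)$. We claim that
\begin{equation}\label{eq:Th}
|Th(x)|+|(Th)'(x)|\le\eps(1+|x|)^{-2}\qquad\forall x\notin(0,\tfrac34).
\end{equation}
For $x\le-1$ and for $x\ge\frac34$ this follows from lemma \ref{lem:local}, because $h_0$ is supported in $[0,\frac12]$. For $-1\le x\le0$ write
\[
Th(x)=\int_\R\rho(\xi/2M)\,\widehat{h_0}(\xi)\,e^{-i\pi\xi^2/n}e(x\xi)\,d\xi .
\]
The part outside $[0,M+1]$ is negligible by \eqref{eq:hidden}. On $[0,M+1]$ the factor $\rho$ equals $1$ and the other factors are entire, so we may move the path to $\Gamma$. On $\Gamma$ we have $\Re\xi\ge0\ge\Im\xi$. Both exponentials then have absolute value at most $1$, and \eqref{eq:hidden} applies again. The derivative is treated in the same way. This proves \eqref{eq:Th}, and with it the second half of \eqref{it:close}.

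The Fourier transform of $\ov{Th}$ at $-j$ is $\rho(j/2M)e^{i\pi j^2/n}\ov{\widehat{h_0}(j)}$. By \eqref{eq:cond} this equals $b_{-j}$ for $1\le j\le M$. At all other integers it is negligible or zero. So Poisson summation shows that
\[
\sum_{m\in\Z}\ov{Th(x+m)}-\sum_{j=1}^Mb_{-j}e(-jx)
\]
is negligible in $C^1$. By \eqref{eq:Th}, on $[0,\frac12]$ the terms with $m\ne0$ may be dropped. Finally $\sum_{j>M}b_je(jx)$ is negligible in $C^1$, by \eqref{it:coef}. These facts, with $b_0=0$ and the estimate for $h-h_0$, give the first half of \eqref{it:close}.
\end{proof}

\subsection{Intermediate remarks}

The remarks here are heuristic and will not be used. It may seem that both endpoints could be treated at once in lemma \ref{lem:main}. The difficulty is that $T$ moves the frequency $j$ to the right by $j/n$. The positive frequencies move away from the left endpoint, which is why so few conditions were needed there. At the right endpoint they leave the interval. Stopping them would take about $M^2/n$ further conditions, and the bound on the Dirichlet integral would grow by as much.

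So we keep only the left part of $g$, and we must choose where to cut it. The pigeonhole principle gives an interval of length $\ell$ over which the Dirichlet integral is at most $CL^{-2}$. This is far from enough, as cutting there could cost nearly as much as the jump of the Gauss sum. We need an interval over which the integral is a negative power of $n$.

The shape of the construction also explains why it gives nothing in the uniform norm. We do not know where the zeros of $B$ are. A zero at distance about $\nu$ from the circle makes $g$ and $b$ quite different on an interval of length $\nu$. The $L^2$ norm can afford this, and the uniform norm cannot.

\subsection{Joining the two endpoints}

Fix $g$ and $\beta$ from lemma \ref{lem:main}. They, $b$, and their first derivatives are bounded on $\R$ wherever we use them in products, by a power of $n$: this holds for $\beta$ by \eqref{it:beta}, for $b$ by \eqref{it:coef}, and for $g$ we only use $|g|=1$. For an interval $J$ put
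\[
\mu(J)=\int_J\int_0^\nu|g'(x+iy)|^2\,dy\,dx,\qquad F(x)=\mu([0,x]).
\]
Let $U(t,x)=T^t\beta(x)$ and $p(x)=U(\frac12,x)$. Since $T\beta=\ov\beta$, the function $p$ is \emph{real}. Thus for each $x$ there is a path from the unit circle to the real axis. It goes from $g(x)$ to $b(x)$ as $y$ increases to $\nu$, and then from $\beta(x)$ to $p(x)$ as $t$ increases to $\frac12$. We measure its size by
\[
R(x)=\nu F'(x)+E(x)+S(x),
\]
where
\begin{align*}
E(x)&=\frac1{4\pi n}\int_0^{1/2}|\partial_xU(t,x)|^2\,dt,\\
S(x)&=\sum_{k\ge1}\ \sum_{j=1}^{2^{k-1}}\big|U(j2^{-k},x)-U((j-1)2^{-k},x)\big|^2 .
\end{align*}

\begin{lem}\label{lem:R}
Let $J$ be an interval of length $\ell$ with $3J\subset[0,\frac12]$. Then
\begin{equation}\label{eq:grad}
\|\beta'\|_{L^2(2J)}^2\le CM\mu(3J)+\eps ,
\end{equation}
and there is a point $x\in J$ with $R(x)\le C\mu(3J)+\eps$.
\end{lem}

\begin{proof}
For $0\le y\le1/M$ let $\phi_y(x)=g'(x+i\nu-iy)$. Its Fourier coefficients are $2\pi ij\,b_je^{2\pi jy}$. By \eqref{it:coef} it is bounded by a power of $n$, and the bounded multiplier $\rho(\xi/2M)e^{-2\pi y\xi}$ takes it to $b'$, up to a negligible error. Lemma \ref{lem:local} therefore gives
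\[
\|b'\|^2_{L^2(2J)}\le C\|\phi_y\|^2_{L^2(3J)}+\eps .
\]
Averaging over $y$ and using \eqref{it:close} we get \eqref{eq:grad}.

Write $\beta'=f+f^\circ$ with $f=\beta'\mathbf 1_{2J}$. By lemma \ref{lem:local}, $\Theta_tf^\circ$ and its derivative are negligible on $J$ for $|t|\le1$. Since $\partial_xU=\Theta_t\beta'$, we get
\[
\int_JE\le Cn^{-1}\|f\|_2^2+\eps .
\]
To estimate $S$ we use the equation $\partial_tU=\frac i{4\pi n}\partial_x^2U$, which gives
\[
U(t+\tau,\cdot)-U(t,\cdot)=\frac i{4\pi n}\int_t^{t+\tau}\partial_x\Theta_s(f+f^\circ)\,ds .
\]
On $J$ the contribution of $f^\circ$ is at most $\tau\eps$. On $f$ the right hand side acts as a multiplier supported in $[-8M,8M]$, of absolute value at most
\[
\frac{|e^{-i\pi\tau\xi^2/n}-1|}{2\pi|\xi|}\le\min\Big(\frac1{\pi|\xi|},\frac{\tau|\xi|}{2n}\Big)
\le C\min\Big(\sqrt{\frac\tau n},\frac{\tau M}n\Big).
\]
Taking $\tau=2^{-k}$ and summing,
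\[
\int_JS\le\frac Cn\sum_{k\ge1}\min\Big(1,\frac{M^2}{2^kn}\Big)\|f\|_2^2+\eps\le\frac{CL}n\|f\|_2^2+\eps .
\]
Together with \eqref{eq:grad} this gives
\[
\int_JR\le C\Big(\nu+\frac{LM}n\Big)\mu(3J)+\eps\le C\ell\mu(3J)+\eps ,
\]
and the required point exists.
\end{proof}

The next lemma is the local form of \eqref{eq:wind}. It ends with the fact that an arc and its chord enclose an area of third order, which is also the source of the exponent $\frac13$ in \cite{K10}.

\begin{lem}\label{lem:quant}
There is a real number $\theta$ such that for all $x\in[0,\frac12]$,
\begin{align}
|g(x)-\beta(x)|^2+|\beta(x)-p(x)|^2&\le CR(x)+\eps,\label{eq:short}\\
\dist\big(2F(x)-\theta,\ \pi\Z\big)&\le CR(x)+\eps .\label{eq:quant}
\end{align}
\end{lem}

\begin{proof}
By Cauchy--Schwarz,
\begin{equation}\label{eq:vert}
\Big(\int_0^\nu|g'(x+iy)|\,dy\Big)^2\le\nu F'(x).
\end{equation}
The term $k=1$ of $S$ is $|\beta-p|^2$. With \eqref{it:close} this proves \eqref{eq:short}.

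Write $g=e^{i\varphi}$ on $\R$, with $\varphi$ real and smooth, and put
\[
A_1(x)=\int_0^\nu\Im(\ov g\,\partial_yg)(x+iy)\,dy,\qquad
A_2(x)=\int_0^{1/2}\Im(\ov U\partial_tU)(t,x)\,dt .
\]
The Cauchy--Riemann equation $\partial_yg=ig'$ and the Schr\"odinger equation give, respectively,
\begin{align*}
\partial_y\Im(\ov g\,\partial_xg)-\partial_x\Im(\ov g\,\partial_yg)&=-2|g'|^2,\\
\partial_t\Im(\ov U\partial_xU)-\partial_x\Im(\ov U\partial_tU)&=-\frac1{4\pi n}\partial_x|\partial_xU|^2 .
\end{align*}
Integrate the first over $0\le y\le\nu$ and the second over $0\le t\le\frac12$. As $p$ is real, we get
\[
2F'=\varphi'+A_1'-\Im(\ov bb'),\qquad-\Im(\ov\beta\beta')=A_2'-E'.
\]
On $[0,\frac12]$ the difference between $\Im(\ov bb')$ and $\Im(\ov\beta\beta')$ is negligible. Hence, for some constant $\theta$,
\begin{equation}\label{eq:stokes}
2F-\theta=\varphi+A_1+A_2-E+O(\eps)\qquad\text{on }[0,\tfrac12].
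\end{equation}

We now replace the path from $g(x)$ to $p(x)$ by its chord. First,
\[
A_1-\Im(\ov gb)=\int_0^\nu\Im\Big(\ov{\big(g(x+iy)-g(x)\big)}\,\partial_yg(x+iy)\Big)\,dy ,
\]
and this is at most $\nu F'$ in absolute value, by \eqref{eq:vert}. Next we use the identity
\begin{equation}\label{eq:tri}
\Im(\ov{z_1}z_2)+\Im(\ov{z_2}z_3)-\Im(\ov{z_1}z_3)=\Im\big(\ov{(z_2-z_1)}(z_3-z_2)\big).
\end{equation}
The sums
\[
\sum_{j=1}^{2^{k-1}}\Im\Big(\ov{U((j-1)2^{-k},x)}\;U(j2^{-k},x)\Big)
\]
converge to $A_2(x)$ as $k\to\infty$, and for $k=1$ the sum is $\Im(\ov\beta p)$. By \eqref{eq:tri}, passing from $k-1$ to $k$ changes it by no more than the $k$-th term of $S(x)$. So $|A_2-\Im(\ov\beta p)|\le S$. One more application of \eqref{eq:tri}, to the points $g$, $\beta$, $p$, gives by \eqref{eq:short}
\[
A_1+A_2=\Im(\ov gp)+O(R+\eps)=-p\sin\varphi+O(R+\eps).
\]

Let $\delta=|g-p|$, so that $\delta^2\le CR+\eps$. Since $p$ is real, $|\sin\varphi|\le\delta$ and $|p-\cos\varphi|\le\delta$. Thus \eqref{eq:stokes} becomes
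\[
2F-\theta=\varphi-\sin\varphi\cos\varphi+O(R+\eps).
\]
Finally, $\dist(\varphi-\sin\varphi\cos\varphi,\pi\Z)\le C|\sin\varphi|^3\le C\delta^2$.
\end{proof}

\begin{lem}\label{lem:quiet}
There exist $X\in[\ell,\frac12-\ell]$ and $\sigma\in\{1,-1\}$ such that $|\beta-\sigma|\le Cn^{-4}$ on $[X-\ell,X+\ell]$.
\end{lem}

\begin{proof}
Let $m=\lfloor1/(6\ell)\rfloor$, and for $0\le j<m$ define $J_j$ by $3J_j=[3\ell j,3\ell(j+1)]$. We first show that $\mu(3J_j)\le n^{-10}$ for some $j$. Assume not, and put
\[
v_j=2F(3\ell j)-\theta,\qquad D(v)=\dist(v,\pi\Z)+n^{-10}.
\]
Then $v_{j+1}-v_j=2\mu(3J_j)>n^{-10}$. Apply \eqref{eq:quant} at the point of $J_j$ given by lemma \ref{lem:R}. It shows that $D\le C(v_{j+1}-v_j)$ somewhere in $[v_j,v_{j+1}]$. Since $D$ is $1$-Lipschitz, this holds on all of that interval, with a larger $C$. Therefore $\int_{v_j}^{v_{j+1}}dv/D(v)\ge c$.

On the other hand, the integral of $1/D$ over a period is at most $CL$, and $v_m-v_0\le CL^3$ by \eqref{it:g}. So
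\[
cL^5\le\int_{v_0}^{v_m}\frac{dv}{D(v)}\le CL^4,
\]
which is false for large $n$.

Let $J$ be one of the $J_j$ with $\mu(3J)\le n^{-10}$, and let $X$ be its centre. By \eqref{eq:grad}, $\beta$ varies by at most $Cn^{-4}$ on $2J=[X-\ell,X+\ell]$. By lemma \ref{lem:R} and \eqref{eq:short}, at some point of $J$ the value of $\beta$ is within $Cn^{-5}$ of both the unit circle and the real axis. It is then within $Cn^{-5}$ of $1$ or of $-1$.
\end{proof}

\begin{lem}\label{lem:G}
There is a function $G$ with $|G|=\mathbf 1_{[0,1]}$ and $\|TG-\ov G\|_2^2\le CL^{11}/n$.
\end{lem}

\begin{proof}
Changing the signs of $g$ and $\beta$ if necessary, assume that $\sigma=1$ in lemma \ref{lem:quiet}. For $x\le\frac12$ define
\[
G(x)=\begin{cases}0&x<0\\ g(x)&0\le x\le X\\ 1&X<x\le\frac12,\end{cases}
\qquad
\beta^*(x)=\begin{cases}\beta(x)&x\le X\\ 1&X<x\le\frac12.\end{cases}
\]
Extend both functions to $\R$ by the symmetry $x\mapsto1-x$. By \eqref{it:close}, \eqref{eq:vert} and \eqref{it:g},
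\begin{equation}\label{eq:Gbeta}
\|G-\beta^*\|_2^2\le C\int_0^1|g-b|^2+\eps\le C\nu L^3\le CL^{11}/n .
\end{equation}

We claim that
\begin{equation}\label{eq:glue}
\|\Theta_0\beta^*-\beta^*\|_2+\|\Theta_1\beta^*-\ov{\beta^*}\|_2\le Cn^{-4}.
\end{equation}
The kernels are even, so it is enough to estimate the norms on $(-\infty,\frac12]$. The function $\beta^*-\beta$ vanishes on $(-\infty,X]$, is $O(n^{-4})$ on $[X,X+\ell]$, and has $L^2$ norm at most $C$. By lemma \ref{lem:local},
\[
\|\Theta_t(\beta^*-\beta)\|_{L^2(-\infty,X)}\le Cn^{-4}\qquad(t=0,1).
\]
Since $\Theta_0\beta=\beta$ and $\Theta_1\beta=\ov\beta$, this gives the claim on $(-\infty,X]$. Similarly, $\beta^*-1$ is $O(n^{-4})$ on $[X-\ell,\frac12+\ell]$ and is bounded everywhere by a power of $n$. Since $\Theta_t1=1$, lemma \ref{lem:local} gives the claim on $[X,\frac12]$.

As $\Theta_1=T\Theta_0$ and $T$ is unitary, \eqref{eq:glue} implies that $\|T\beta^*-\ov{\beta^*}\|_2\le Cn^{-4}$. With \eqref{eq:Gbeta} this proves the lemma.
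\end{proof}

\begin{proof}[Proof of the theorem]
We pass to a sequence by averaging over the position of the sampling points, that is, by the Zak transform. Let $f(x)=G(x)e^{i\pi nx^2}$. By \eqref{eq:T},
\[
n\widehat f(ny)=\omega(y)\,TG(y),\qquad\omega(y)=\sqrt n\,e^{i\pi/4}e^{-i\pi ny^2}.
\]
For $s,y\in[0,1]$ put
\[
Q_s(y)=\sum_{k=0}^{n-1}f\Big(\frac{k+s}n\Big)\,e(-(k+s)y).
\]
As a function of $s$, its $j$-th Fourier coefficient is
\[
\int_0^nf(t/n)\,e(-t(y+j))\,dt=\omega(y+j)\,TG(y+j).
\]
Parseval's identity in $s$, followed by integration in $y$, gives
\[
\int_0^1\!\!\int_0^1\big|Q_s(y)-\omega(y)\ov{G(y)}\big|^2\,ds\,dy=n\|TG-\ov G\|_2^2\le CL^{11}.
\]
Choose $s$ for which the integral in $y$ is at most $CL^{11}$, and put $a_k=f((k+s)/n)$. Then $|a_k|=1$ and $|P(e(-y))|=|Q_s(y)|$, while $|\omega\ov G|=\sqrt n$ on $[0,1]$. Hence
\[
\eta^2:=\int_\T\big(|P|-\sqrt n\,\big)^2\le CL^{11}.
\]
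If $q\ge\sqrt n$, moving each $a_k$ to a nearest $q$-th root of unity changes $P$ by at most $\pi\sqrt n/q\le\pi$ in $L^2$. So this bound survives.

It remains to deduce the second inequality from the first. Write $P=\sqrt n\,W+Y$ with $|W|=1$ and $\|Y\|_2=\eta$. Let $V$ be the de la Vall\'ee Poussin kernel whose coefficients equal $1$ on $[-n,n]$. It satisfies $\|V\|_1\le3$ and $\|V\|_2\le2\sqrt n$. Since $P=P*V$, we get $\|P\|_\infty\le3\sqrt n+2\eta\sqrt n$. Therefore
\[
\|P\|_4^4-n^2=\int_\T\big(|P|^2-n\big)^2\le\big(\|P\|_\infty+\sqrt n\,\big)^2\eta^2\le CnL^{22}.\qedhere
\]
\end{proof}

\end{document}
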